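\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\gep}{\varepsilon}

\begin{document}

\title{The critical rate of the contact process on an arbitrary graph with a large degree, and the oriented truncation question}
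\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the contact process on a connected graph about which nothing is assumed except that all degrees are at least $D$. We prove that it is supercritical once the infection rate exceeds $(1+CD^{-1/3})/D$, where $C$ is a universal constant: it survives with positive probability if the graph is infinite, and it lives for a time exponential in the number of vertices if the graph is finite. In particular, $D\lambda_c$ converges to $1$ as $D\to\infty$, uniformly over all infinite connected $D$-regular graphs. We also prove that the long-range contact process and long-range oriented percolation on $\Z^d$ survive whenever their total weight exceeds a universal constant. This settles the truncation question of van Enter, de Lima and Valesin for arbitrary weights and in every dimension, including $d=1$. The proofs apply, at all time scales simultaneously, the capacity argument that Erhard and Poisat used for Wiener sausages.
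\end{abstract}

\section{Introduction}

{\it Notation.} Graphs are simple and locally finite. We write $|A|$ for the cardinality of a set $A$, and $a\wedge b$ for the minimum of $a$ and $b$. The letters $c$ and $C$ stand for positive universal constants: they depend neither on the graph, nor on the dimension, nor on any parameter. Their values may vary between occurrences, except when they carry an index.

\subsection{Introduction to the model}

In the contact process $(\xi_t)_{t\ge0}$ on a graph $\Gamma$, each infected vertex recovers at rate $1$ and infects each of its neighbours at rate $\lambda$. Here $\xi_t$ is the set of infected vertices at time $t$; see Liggett \cite{L99} for the construction. The process {\it survives} if $\xi_t\ne\emptyset$ for all $t$. If $\Gamma$ is infinite and connected, $\lambda_c(\Gamma)$ is the infimum of the rates at which the process started from one vertex survives with positive probability. If $\Gamma$ is finite, $\tau_\Gamma$ is the extinction time of the process started with all vertices infected.

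On a $D$-regular graph, a comparison with a branching process gives $\lambda_c\ge1/D$. This bound is asymptotically exact for $\Z^d$ as $d\to\infty$ \cite{HL81,G83}, for regular trees \cite{P92}, and for lattices with a long range \cite{BDS89}. Each of these results uses the geometry of the graph at hand. Our first question is whether the geometry matters at all.

Our second question concerns two long-range models, both defined by non-negative weights $w=(w_y)_{y\in\Z^d}$ with $d\ge1$.
\begin{itemize}
\item[(CP)] The contact process on $\Z^d$ in which $x$ infects $x+y$ at rate $w_y$. Here $w_0=0$.
\item[(OP)] Oriented percolation on $\Z^d\times\{0,1,\dots\}$ in which the edges from $(x,k)$ to $(x+y,k+1)$ are open independently with probability $w_y$. Here $w_y\le1$, and survival means that an infinite open path starts at the origin.
\end{itemize}
To {\it truncate} at range $L$ is to replace $w_y$ by $0$ whenever $|y|>L$. The {\it truncation question} asks whether $\sum_yw_y=\infty$ implies that some truncation survives with positive probability. Its unoriented version goes back to Sidoravicius, Surgailis and Vares \cite{SSV99}. For (CP) and (OP) it was raised by van Enter, de Lima and Valesin \cite{ELV16}. They gave a positive answer for $d\ge2$ and symmetric weights carried by the coordinate axes, and left the case $d=1$ open. Alves, Hil\'ario, de Lima and Valesin \cite{AHLV17} treated weights that do not vanish at infinity.

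\subsection{Main Results}

\begin{theorem}\label{thm:graph}
There are universal constants $c$ and $C$ with the following property. Let $\Gamma$ be a connected graph whose degrees are all at least $D\ge1$, and let
\[
\lambda=\frac{1+\gep}{D},\qquad\gep\ge CD^{-1/3}.
\]
\begin{itemize}
\item[\rm(a)] If $\Gamma$ is infinite, the contact process started from any vertex survives with probability at least $c(\gep\wedge1)$.
\item[\rm(b)] If $\Gamma$ has $n$ vertices, then $\bbP(\tau_\Gamma\le t)\le C(1+t)\exp\{-c(\gep\wedge1)^2n\}$ for all $t\ge0$.
\end{itemize}
In particular, every infinite connected $D$-regular graph satisfies
\begin{equation}\label{eq:regular}
1\le D\,\lambda_c(\Gamma)\le1+CD^{-1/3}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:lr}
There is a universal constant $C$ with the following property. Let $d\ge1$ and let $w$ be finitely supported, with $M=\sum_yw_y>0$ and $w_*=\max_yw_y$. In both {\rm(CP)} and {\rm(OP)}, the survival probability is zero if $M<1$, and is positive if
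\begin{equation}\label{eq:criterion}
M\ge1+C(w_*/M)^{1/3}.
\end{equation}
Moreover, it converges to $1$ as $M\to\infty$, uniformly in $d$ and $w$.
\end{theorem}

Note that \eqref{eq:criterion} holds whenever $M\ge1+C$. Applying the theorem to truncated weights answers the truncation question.

\begin{corollary}\label{cor:trunc}
Let $d\ge1$ and $\sum_yw_y=\infty$. In both {\rm(CP)} and {\rm(OP)}, the survival probability of the model truncated at range $L$ converges to $1$ as $L\to\infty$.
\end{corollary}

\subsection{Discussion}

Items (1)--(3) compare the results with earlier work. Items (4)--(5) explain the method and its sources.\medskip

\noindent{\bf(1)} The second moment method of \cite{HL81,G83,CD83} needs two independent random walks to meet rarely, and it fails on recurrent graphs. The block construction of \cite{BDS89} relies on Euclidean geometry. We know of no earlier bound of order $1/D$, with any constant, that is valid on all infinite connected regular graphs. On finite graphs, Ganesh, Massouli\'e and Towsley \cite{GMT05} obtain long survival from an isoperimetric assumption. For $\lambda>\lambda_c(\Z)$, the extinction time is exponential in $n$ on connected graphs of bounded degree \cite{MMVY16}, and Schapira and Valesin \cite{SV17} proved a lower bound $\exp\{n/(\log n)^{1+o(1)}\}$ on all connected graphs. The case $D=1$ of Theorem~\ref{thm:graph}(b) removes this logarithm when $\lambda$ exceeds a universal constant. We do not reach all $\lambda>\lambda_c(\Z)$.\medskip

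\noindent{\bf(2)} The error term in \eqref{eq:regular} cannot be smaller than a power of $D$: on $\Z$ with range $D/2$, it is of order $D^{-2/3}$ by \cite{BDS89}. For small $\gep$, the order $\gep$ in (a) is optimal on regular graphs, by Section~\ref{S3}, and the order $\gep^2n$ in (b) is that of the complete graph.\medskip

\noindent{\bf(3)} For unoriented bond percolation, Hartarsky, Severo and Teixeira \cite{HST26} recently proved that $p_c\le C/D$ on transitive graphs of superlinear growth, as conjectured by Easo and Hutchcroft \cite{EH23}. Their proof goes through an isoperimetric criterion for unoriented weighted graphs. In that setting $C$ cannot be replaced by $1+o(1)$, see \cite{EH23}, and regularity alone does not even imply $p_c<1$. Thus \eqref{eq:regular} has no counterpart for $p_c$. On finite graphs, Christoph, Morawski and Wigderson \cite{CMW26} relate the appearance of large percolation clusters to the spectral radius.\medskip

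\noindent{\bf(4)} The starting point is the idea of Erhard and Poisat \cite{EP16}. The number of random paths that meet a given set is governed by the capacity of that set. The capacity of a path is in turn bounded from below through the energy of its occupation measure. Paths of a given duration therefore link up as soon as their intensity, multiplied by their capacity, is large.

In \cite{EP16} this is used at one scale, together with a partition of space into boxes. An arbitrary graph has no boxes, so we use it at every scale. We show that the cluster of a point hits every space-time target, inside every space-time domain, at least a fixed fraction as often as a random walk with mean lifetime $T$. Two such walks can be linked by adding edges with an intensity inversely proportional to their capacity, and this increases $T$. On a connected graph that capacity grows at least like $\sqrt T$, until it reaches the size of the graph. The total cost over all scales is therefore bounded.\medskip

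\noindent{\bf(5)} R\'ath and Rokob \cite{RR22} ran a capacity argument over a sequence of scales for a Poisson cloud of random walks on $\Z^d$. Paying for each scale by a small increase of the parameter, with the heat kernel as input, is in the spirit of Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY20}. Our use of Russo's formula conditionally on a cluster follows Duminil-Copin and Tassion \cite{DT16}. Lemma~\ref{lem:first} is a version with killing of the path counting in \cite{CD83,G83}, and Section~\ref{S5.1} uses Nash's method. The step that appears to be new is Lemma~\ref{lem:flow}, a maximum principle over all domains and targets.

\subsection{Open questions}

\noindent{\bf(1)} What is the order of the supremum of $D\lambda_c(\Gamma)-1$ over infinite connected $D$-regular graphs? It lies between $D^{-2/3}$ and $D^{-1/3}$. A chain of nearly complete graphs suggests that it is about $D^{-1/2}$.\medskip

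\noindent{\bf(2)} For which irregular graphs may the minimal degree in Theorem~\ref{thm:graph} be replaced by the spectral radius of the adjacency matrix?

\subsection{Outline}

Section~\ref{S2} introduces killed walks and their capacity in a finite space-time graph. Section~\ref{S3} gives the lower bounds on the critical parameters, which are classical. Section~\ref{S4} gives the upper bounds in three steps: (i) a second moment computation compares the cluster with a walk that has a short lifetime, (ii) the lifetime is increased, and (iii) the time step is sent to zero. The Green function and capacity estimates needed there are proved in Section~\ref{S5}.

\section{Preliminaries on killed walks and capacity}\label{S2}

Let $W\subseteq V$ be finite sets, and let $Q=(Q(x,y))_{x\in W,y\in V}$ be a non-negative matrix such that
\begin{equation}\label{eq:sub}
\sum_{y\in V}Q(x,y)\le1\quad(x\in W),\qquad\sum_{x\in W}Q(x,y)\le1\quad(y\in W).
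\end{equation}
Let $Q_W$ be its restriction to $W\times W$, and put
\begin{equation}\label{eq:g}
\bar q_j=\max_{x,y\in W}Q_W^j(x,y),\qquad g(m)=m\sum_{j\ge0}\ee^{-mj}\bar q_j,\qquad m>0.
\end{equation}
As we shall see, $1/g(m)$ bounds from below the order of the capacity of a path of length $1/m$.

Fix an integer $N\geq1$. The elements of $\bbS=V\times\{0,\dots,N\}$ are called {\it sites}, and $V\times\{k\}$ is {\it layer} $k$. If $x\in W$, $Q(x,y)>0$ and $k<N$, we draw an oriented edge $e$ from $u=(x,k)$ to $v=(y,k+1)$, and write $Q(e)=Q(u,v)=Q(x,y)$. For all other pairs of sites, $Q(u,v)=0$. A path $\gamma$ has length $|\gamma|\ge0$ and weight $Q(\gamma)=\prod_{e\in\gamma}Q(e)$.

A {\it domain} is a pair $(U,B)$ of disjoint sets of sites with $U\subseteq W\times\{0,\dots,N-1\}$. Let $\Pi_{U,B}(z)$ be the set of paths that start at $z$, end in $B$, and have all their other sites in $U$. For $m\ge0$, define
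\begin{equation}\label{eq:h}
h^m_{U,B}(z)=\sum_{\gamma\in\Pi_{U,B}(z)}\ee^{-m|\gamma|}Q(\gamma).
\end{equation}
This function equals $1$ on $B$ and $0$ outside $U\cup B$. We write $h$ when $m$, $U$ and $B$ are clear.

The {\it forward walk} moves from $u\in U$ to $v$ with probability $\ee^{-m}Q(u,v)$ and dies with the remaining probability. It stops when it leaves $U$. It {\it succeeds} if it stops in $B$, and {\it fails} otherwise. Its law when started at $z$ is $\mathrm P_z$, so that $h(z)$ is the probability of success. Let $\cR$ be the set of sites of $U$ that it visits. The Green function is $G(u,v)=\mathrm P_u(v\in\cR)$ for $u,v\in U$. It satisfies
\begin{equation}\label{eq:Gbound}
G(u,v)\le\ee^{-mj}\bar q_j\qquad\text{if $v$ lies $j\ge0$ layers after $u$.}
\end{equation}

\begin{definition}
Given $m$ and $(U,B)$, the capacity of a set $A\subseteq U$ is
\begin{equation}\label{eq:cap}
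\cp(A)=\sum_{u\in A}\sum_{v\notin A}\ee^{-m}Q(u,v)\,h^m_{U\setminus A,B}(v).
\end{equation}
\end{definition}

The capacity counts the paths coming from $B$ that meet $A$. To make this precise, let the {\it backward walk} move from $v\in U$ to $u\in U$ with probability $\ee^{-m}Q(u,v)$ and die with the remaining probability. This is possible by the second condition in \eqref{eq:sub}. Start it from the finite measure on $U$ that gives mass $\sum_{b\in B}\ee^{-m}Q(u,b)$ to $u$. Let $\nu$ be the resulting measure, and let $R\subseteq U$ be the range of the backward walk. Reversing the trajectory up to its first visit to $A$ gives
\begin{equation}\label{eq:hit}
\cp(A)=\nu(R\cap A\ne\emptyset).
\end{equation}
In particular, the capacity is non-decreasing in $A$. In the same way, $\nu(u\in R)=h(u)$, and $\nu(u,v\in R)=G(u,v)h(v)$ if $u$ is not in a later layer than $v$. The Cauchy--Schwarz inequality applied to $|R\cap A|$ now yields the energy bound
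\begin{equation}\label{eq:energy}
\Big(\sum_{u\in A}h(u)\Big)^2\le2\,\cp(A)\sum_{u,v\in A}G(u,v)h(v).
\end{equation}

\section{Proof of the lower bounds}\label{S3}

Suppose that every infected vertex sends out infections at total rate $M$. This is the case in (CP), and on a $D$-regular graph with $M=\lambda D$. If infections landing on infected vertices are counted as new individuals, one obtains a branching process with birth rate $M$ and death rate $1$ which dominates $|\xi_t|$. Started from one individual, it survives with probability $\max\{0,1-1/M\}$. This proves the first inequality in \eqref{eq:regular} and the first claim of Theorem~\ref{thm:lr} for (CP). In (OP), the expected number of open paths of length $k$ from the origin is $M^k$, which tends to $0$ if $M<1$.

\section{Proof of the upper bounds}\label{S4}

In Section~\ref{S4.1} we state three lemmas and combine them into a comparison between percolation and the forward walk. The theorems are deduced in Section~\ref{S4.2}, and the three lemmas are proved in Section~\ref{S4.3}.

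\subsection{Comparison with a random walk}\label{S4.1}

Open each edge $e$ of $\bbS$ independently with probability $p(e)$. Let $\theta^p_{U,B}(z)$ be the probability that some path in $\Pi_{U,B}(z)$ is open. For $\beta\ge0$, define $p^\beta$ by
\begin{equation}\label{eq:pbeta}
1-p^\beta(e)=(1-p(e))\,\ee^{-\beta Q(e)}.
\end{equation}
Thus $p^\beta$ is obtained from $p$ by {\it sprinkling}, that is, by opening each edge $e$ with an additional independent chance $1-\ee^{-\beta Q(e)}$. Note that $p^\beta\le p+\beta Q$.

\begin{definition}
Let $\kappa\in(0,1]$ and $m\ge0$. We say that $\cD(p,\kappa,m)$ holds if
\[
\theta^p_{U,B}(z)\ge\kappa\,h^m_{U,B}(z)\qquad\text{for every domain $(U,B)$ and every site $z$.}
\]
\end{definition}

This property is preserved when $p$ is increased. The first lemma establishes it for a short lifetime, and the second one extends the lifetime.

\begin{lemma}\label{lem:first}
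Let $\gep_0\in(0,1)$ and $\zeta>0$. Suppose that each column of $Q$ has at most one entry larger than $\zeta$, and that
\begin{equation}\label{eq:super}
Q(e)\le p(e)\big[1-\gep_0(1-Q(e))\big]\qquad\text{for every edge }e.
\end{equation}
Then $\cD(p,\gep_0/2,2\zeta/\gep_0)$ holds.
\end{lemma}

\begin{lemma}\label{lem:flow}
Let $0<m_1<m_0$ and suppose that $\cD(p,\kappa,m_0)$ holds. Then $\cD(p^\beta,\kappa/\ee,m_1)$ holds with
\begin{equation}\label{eq:cost}
\beta=\frac{2\ee}{\kappa}\bigg[\int_{m_1}^{m_0}g(m)\frac{\dd m}{m}+\Big(\int_{m_1}^{m_0}\sqrt{g(m)}\,\frac{\dd m}{m}\Big)^2\bigg].
\end{equation}
\end{lemma}

The third lemma says that a cluster with a large capacity is very likely to reach its target after a further sprinkling.

\begin{lemma}\label{lem:sprinkle}
Suppose that $\cD(p,\kappa,m)$ holds. Fix a domain $(U,B)$ and a set $S$ of sites. Let $\omega$ be a configuration with independent edges, each open with probability at least $p(e)$. Let $\omega_\beta$ be obtained from $\omega$ by sprinkling with parameter $\beta$ the edges that start in $U$. Let $\cC_\beta$ be the set of sites that can be reached from $S$ in $\omega_\beta$, including $S$ itself. Then, for all $K\ge0$,
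\[
\bbP\big(\cp(\cC_0\cap U)\ge K,\ \cC_\beta\cap B=\emptyset\big)\le\ee^{-\kappa K\beta}.
\]
\end{lemma}

We now choose $Q$ and $p$. There are three cases, each involving a parameter $\eta$ and a size $n\le\infty$.
\begin{itemize}
\item[(G)] For the graph $\Gamma$ of Theorem~\ref{thm:graph}, let $q(x,y)=1/D$ if $x$ and $y$ are neighbours, and $q(x,y)=0$ otherwise. Let $n$ be the number of vertices and $\eta\in[1/D,1]$.
\item[(CP)] Let $q(x,x+y)=w_y/M$, $n=\infty$ and $\eta\in[w_*/M,1]$.
\item[(OP)] Let $q(x,x+y)=w_y/M$, $n=\infty$ and $\eta\in[w_*/M,1/2]$. This requires $w_*\le M/2$.
\end{itemize}
In all cases $q(x,y)\le\eta$, and $q(x):=\sum_yq(x,y)=\sum_yq(y,x)\ge1$. Let $W$ be a finite set of vertices, equal to the whole graph if $n<\infty$. Let $V$ consist of $W$ and of all $y$ such that $q(x,y)>0$ for some $x\in W$. Put $\gep_0=\eta^{1/3}/2$.

In cases (G) and (CP), we take a time step $\delta>0$ with $\delta\max_{x\in W}q(x)\le1/2$, and set, for $x\in W$ and $y\ne x$,
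\begin{equation}\label{eq:Qp}
\begin{aligned}
Q(x,y)&=\delta q(x,y),&\qquad Q(x,x)&=1-\delta q(x),\\
p(x,y)&=\delta q(x,y)/(1-\gep_0),&p(x,x)&=1-\delta(1-\gep_0).
\end{aligned}
\end{equation}
In case (OP), we set $\delta=1$, $Q=q$ and $p=q/(1-\gep_0)$. In every case $p$ takes values in $[0,1]$, condition \eqref{eq:sub} holds, and the rows of $Q$ sum to $1$. The following estimate is proved in Section~\ref{S5.1}.

\begin{lemma}\label{lem:green}
In all three cases, $g(\delta\mu)\le\mu+\min\{\eta,C\sqrt\mu\}$ for every positive $\mu\ge n^{-2}$.
\end{lemma}

\begin{proposition}\label{prop:main}
There is a universal constant $C_1$ such that, in all three cases, $\cD(p^{\beta_1},\kappa_1,\delta n^{-2})$ holds with
\[
\beta_1=C_1\eta^{1/3},\qquad\kappa_1=\frac{\eta^{1/3}}{4\ee}.
\]
\end{proposition}

\begin{proof}
We check the assumptions of Lemma~\ref{lem:first} with $\zeta=\delta\eta$. Only diagonal entries of $Q$ can exceed $\zeta$. Condition \eqref{eq:super} is clear for the edges with $Q(e)/p(e)=1-\gep_0$. For the remaining edges, since $q(x)\ge1$,
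\[
\frac{Q(x,x)}{p(x,x)}=\frac{1-\delta q(x)}{1-\delta(1-\gep_0)}\le1-\delta\big(q(x)-1+\gep_0\big)\le1-\gep_0\delta q(x)=1-\gep_0(1-Q(x,x)).
\]
Hence $\cD(p,\eta^{1/3}/4,\delta\mu_0)$ holds with $\mu_0=4\eta^{2/3}\le4$. Note that $\mu_0>n^{-2}$, because $n\ge1/\eta$.

By Lemma~\ref{lem:green}, $g(\delta\mu)\le\mu+C\eta^{2/3}\mu^{1/6}$ for $\mu\ge n^{-2}$. For every positive $\mu_1\in[n^{-2},\mu_0)$ we therefore have
\[
\int_{\mu_1}^{\mu_0}g(\delta\mu)\frac{\dd\mu}{\mu}\le C\eta^{2/3},\qquad\int_{\mu_1}^{\mu_0}\sqrt{g(\delta\mu)}\,\frac{\dd\mu}{\mu}\le C\eta^{1/3}.
\]
So the cost \eqref{eq:cost} is at most $C_1\eta^{1/3}$, and Lemma~\ref{lem:flow} gives $\cD(p^{\beta_1},\kappa_1,\delta\mu_1)$. If $n<\infty$, take $\mu_1=n^{-2}$. If $n=\infty$, let $\mu_1\to0$ and use the continuity of \eqref{eq:h} in $m$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:graph} and \ref{thm:lr}}\label{S4.2}

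We first relate cases (G) and (CP) to the contact process. Fix $W$, $\beta$ and a subset of layer $0$. Under $p^\beta$, the sets of vertices reached in successive layers form a Markov chain on the subsets of $V$. We stop this chain when it is no longer contained in $W$. By \eqref{eq:pbeta} and \eqref{eq:Qp}, as $\delta\to0$,
\[
p^\beta(x,y)=\delta\alpha q(x,y)+O(\delta^2)\quad(y\ne x),\qquad1-p^\beta(x,x)=\delta r+O(\delta^2),
\]
where $\alpha=(1-\gep_0)^{-1}+\beta$ and $r=(1-\gep_0)\ee^{-\beta}$. The transition matrix is thus $I+\delta\mathcal L+O(\delta^2)$, where $\mathcal L$ generates the contact process with infection rates $\alpha q$ and recovery rate $r$, stopped in the same way. The state space is finite, so the chain at step $\lfloor t/\delta\rfloor$ converges in law to that process at time $t$. This is the law at time $rt$ of the stopped contact process with recovery rate $1$ and infection rates $\Lambda(\beta)q$, where $\Lambda(\beta)=\alpha/r$. Since $\eta\le1$, there is a universal constant $C_2\ge1$ such that
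\begin{equation}\label{eq:Lambda}
\Lambda(\beta)\le1+C_2\eta^{1/3}\quad\text{and}\quad r\ge c\qquad\text{for all }\beta\le\beta_1+2\eta^{1/3}.
\end{equation}

Suppose now that $n=\infty$, in any of the three cases. Let $x\in W$ and $z=(x,0)$. Take $U=W\times\{0,\dots,N-1\}$ and $B=\bbS\setminus U$. The rows of $Q$ sum to $1$, so $h^0_{U,B}\equiv1$ and $\cp(\{z\})=1$ for $m=0$. Proposition~\ref{prop:main} and Lemma~\ref{lem:sprinkle}, with $S=\{z\}$, give
\begin{equation}\label{eq:survive}
\theta^{p^{\beta_1+\beta'}}_{U,B}(z)\ge\pi(\beta'):=\max\{\kappa_1,\,1-\ee^{-\kappa_1\beta'}\},\qquad\beta'\ge0.
\end{equation}

In cases (G) and (CP), take $N=\lfloor t/\delta\rfloor$, let $\delta\to0$, and then let $t\to\infty$. A contact process that stays inside $W$ dies out almost surely. Hence the process with rates $\Lambda(\beta_1+\beta')q$, started from $x$, leaves $W$ with probability at least $\pi(\beta')$. As $W$ is arbitrary, it infects infinitely many vertices with at least this probability. On this event it survives almost surely. Indeed, for each fixed $t$, every newly infected vertex has an independent chance $\ee^{-t}$ of not recovering during the next $t$ units of time. In summary,
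\begin{equation}\label{eq:CPsurvive}
\text{the contact process with rates $\Lambda(\beta_1+\beta')q$ survives with probability at least $\pi(\beta')$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lr}]
Consider (CP), whose rates are $Mq$. Taking $\eta=w_*/M$ and $\beta'=0$ in \eqref{eq:CPsurvive}, and using \eqref{eq:Lambda} and monotonicity in the rates, we obtain survival under \eqref{eq:criterion} with $C\ge C_2$. Taking $\eta=1$ instead, we see that the survival probability is at least $\pi(\beta')$ once $M\ge\Lambda(\beta_1+\beta')$. Here $\kappa_1$ and the function $\Lambda$ are universal, so the survival probability tends to $1$ uniformly as $M\to\infty$.

Consider (OP), whose edge probabilities are $Mq$. Given $N$, choose $W$ so large that no path of length at most $N$ from the origin leaves it. Then \eqref{eq:survive} bounds the probability of reaching layer $N$. Moreover,
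\[
p^{\beta_1+\beta'}\le\big(1+(1+C_1)\eta^{1/3}+\beta'\big)q.
\]
Letting $N\to\infty$, we find that the survival probability is at least $\pi(\beta')$ whenever $M\ge1+(1+C_1)\eta^{1/3}+\beta'$. If \eqref{eq:criterion} holds with $C\ge2+C_1$, then $w_*/M\le1/2$, for otherwise $M<2w_*\le2$ would contradict \eqref{eq:criterion}. We may thus take $\eta=w_*/M$ and $\beta'=0$. For the last claim, take $\eta=1/2$, which is allowed when $M\ge2$, and let $\beta'\to\infty$.
\end{proof}

For finite graphs we need one more estimate, which is proved in Section~\ref{S5.2}.

\begin{lemma}\label{lem:path}
In case {\rm(G)} with $n<\infty$, let $m=\delta n^{-2}$ and $T=\lceil1/m\rceil$. Let $U$ consist of $2T$ consecutive layers, and let $B$ be the next layer. If $A\subseteq U$ contains the first layer of $U$, or meets each of its first $T$ layers, then $\cp(A)\ge cn$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
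Assume that $\gep\ge C_2D^{-1/3}$, and set $\eta=1\wedge(\gep/C_2)^3$. Then $\eta\in[1/D,1]$ and $\eta^{1/3}\ge c(\gep\wedge1)$. By \eqref{eq:Lambda}, the rates $\Lambda(\beta)q$ are at most $\lambda$ on each edge, for all $\beta\le\beta_1+2\eta^{1/3}$. Part (a) is now \eqref{eq:CPsurvive} with $\beta'=0$. Together with Section~\ref{S3}, it gives \eqref{eq:regular}.

We turn to (b). Let $m$ and $T$ be as in Lemma~\ref{lem:path}, fix an integer $k\ge1$, and let $N=(k+1)T$. Let $S$ be layer $0$, and for $0\le i<k$ put
\[
U_i=V\times\{iT,\dots,(i+2)T-1\},\qquad B_i=V\times\{(i+2)T\}.
\]
Let $\omega^{(-1)}$ have edge probabilities $p^{\beta_1}$. Obtain $\omega^{(i)}$ from $\omega^{(i-1)}$ by sprinkling with parameter $\eta^{1/3}$ the edges that start in $U_i$. Let $F_i$ be the event that $B_i$ is reached from $S$ in $\omega^{(i)}$, and let $F_{-1}$ be the sure event.

On $F_{i-1}$, consider the set of sites of $U_i$ that are reached from $S$ in $\omega^{(i-1)}$. It contains the first layer of $U_i$ if $i=0$, and it meets each of the first $T$ layers of $U_i$ if $i\ge1$. By Lemma~\ref{lem:path}, its capacity in the domain $(U_i,B_i)$ is at least $cn$. Proposition~\ref{prop:main} and Lemma~\ref{lem:sprinkle} then give
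\[
\bbP(F_{i-1}\setminus F_i)\le\exp\{-c\,\kappa_1\eta^{1/3}n\}\le\exp\{-c\,\eta^{2/3}n\}.
\]
No edge is sprinkled more than twice. Hence, under $p^\beta$ with $\beta=\beta_1+2\eta^{1/3}$, layer $N$ is not reached from layer $0$ with probability at most $k\exp\{-c\eta^{2/3}n\}$. Since $N\ge k/\delta$, letting $\delta\to0$ yields
\[
\bbP(\tau_\Gamma\le rk)\le k\exp\{-c\,\eta^{2/3}n\}.
\]
As $r\ge c$, the choice $k=1+\lfloor t/r\rfloor$ completes the proof.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:first}, \ref{lem:flow} and \ref{lem:sprinkle}}\label{S4.3}

\begin{proof}[Proof of Lemma \ref{lem:first}]
Fix a domain and let $m=2\zeta/\gep_0$. Put $Z_z=1$ on $B$ and $Z_z=0$ outside $U\cup B$. For $z\in U$, define recursively
\[
Z_z=\ee^{-m}\sum_{v:\,Q(z,v)>0}\frac{Q(z,v)}{p(z,v)}\,\mathbf 1\{(z,v)\text{ is open}\}\,Z_v.
\]
Then $\bbE Z_z=h(z)$, and $Z_z>0$ only if some path in $\Pi_{U,B}(z)$ is open. We claim that, for all distinct $z$ and $z'$ in a common layer,
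\begin{equation}\label{eq:moments}
\bbE[Z_z^2]\le\frac2{\gep_0}h(z),\qquad\bbE[Z_zZ_{z'}]\le h(z)+h(z').
\end{equation}
The lemma follows from the first inequality, because $\bbP(Z_z>0)\ge h(z)^2/\bbE[Z_z^2]$ when $h(z)>0$.

We prove \eqref{eq:moments} by backward induction on the layer. Each inequality is clear if one of the sites it involves is outside $U$, since the corresponding variable is then the constant $0$ or $1$. This covers layer $N$. Let now $z,z'\in U$ and assume \eqref{eq:moments} in the next layer. The edges starting in the layer of $z$ are independent of the variables $Z_v$ of the next layer. By \eqref{eq:super} and $\sum_{v'\ne v}Q(z,v')\le1-Q(z,v)$,
\[
\begin{aligned}
\ee^{2m}\bbE[Z_z^2]&=\sum_v\frac{Q(z,v)^2}{p(z,v)}\bbE[Z_v^2]+\sum_{v\ne v'}Q(z,v)Q(z,v')\bbE[Z_vZ_{v'}]\\
&\le\sum_vQ(z,v)h(v)\Big\{\frac2{\gep_0}\big[1-\gep_0(1-Q(z,v))\big]+2(1-Q(z,v))\Big\}=\frac2{\gep_0}\,\ee^mh(z).
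\end{aligned}
\]
Next, the assumption on the columns gives $Q(z,v)Q(z',v)\le\zeta[Q(z,v)+Q(z',v)]$. Separating the terms with $v=v'$, we obtain
\[
\ee^{2m}\bbE[Z_zZ_{z'}]=\sum_{v,v'}Q(z,v)Q(z',v')\bbE[Z_vZ_{v'}]\le\Big(1+\frac{2\zeta}{\gep_0}\Big)\ee^m\big[h(z)+h(z')\big].
\]
Since $1+2\zeta/\gep_0\le\ee^m$, this closes the induction.
\end{proof}

The proof of Lemma~\ref{lem:flow} rests on the following lower bound for the capacity of the forward walk. Its proof is postponed to Section~\ref{S5.2}.

\begin{lemma}\label{lem:walk}
Let $m>0$, let $(U,B)$ be a domain, and let $z\in U$ satisfy $h(z)>0$. Put $a=-m\,\partial_m\log h^m_{U,B}(z)\ge0$. Then
\[
\mathrm E_z\big[\cp(\cR);\text{ the walk fails}\big]\ge\frac{h(z)}{2g(m)}\,\frac{a^2}{2+a}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
{\bf 1st Step: the case of equality.} Let $m>0$ and suppose that $\cD(p^\beta,\kappa',m)$ holds for some $\beta$ and $\kappa'$. Drop $p^\beta$ and $m$ from the notation. Suppose also that
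\begin{equation}\label{eq:touch}
\theta_{U,B}(z)=\kappa'h_{U,B}(z)>0
\end{equation}
for some domain $(U,B)$ and some $z\in U$. We show that, with $a$ as in Lemma~\ref{lem:walk},
\begin{equation}\label{eq:gain}
\partial_\beta\log\theta_{U,B}(z)\ge\frac{\kappa'}{2g(m)}\,\frac{a^2}{2+a}.
\end{equation}

Let $\cC$ be the set of sites reached from $z$ by open paths inside $U$. Let $F$ be the event that no path in $\Pi_{U,B}(z)$ is open. Since $\partial_\beta p^\beta(e)=Q(e)(1-p^\beta(e))$, Russo's formula reads
\[
\partial_\beta\theta_{U,B}(z)=\sum_eQ(e)\,\bbP(e\text{ is closed and pivotal}).
\]
The event $F\cap\{\cC=A\}$ depends only on the edges that start in $A$. On this event, an edge from $u\in A$ to $v\notin A$ is closed and pivotal as soon as some path in $\Pi_{U\setminus A,B}(v)$ is open. The latter condition depends only on edges that start outside $A$. By $\cD(p^\beta,\kappa',m)$ and \eqref{eq:cap},
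\begin{equation}\label{eq:russo}
\partial_\beta\theta_{U,B}(z)\ge\bbE\Big[\sum_{u\in\cC,\,v\notin\cC}Q(u,v)\,\theta_{U\setminus\cC,B}(v);F\Big]\ge\kappa'\,\bbE[\cp(\cC);F].
\end{equation}

We now use the comparison a second time, with the range of the backward walk added to the target. For every fixed $R\subseteq U$, by $\cD(p^\beta,\kappa',m)$ and the equality \eqref{eq:touch},
\[
\begin{aligned}
\bbP(\cC\cap R\ne\emptyset,\,F)&=\theta_{U\setminus R,B\cup R}(z)-\theta_{U,B}(z)\\
&\ge\kappa'\big[h_{U\setminus R,B\cup R}(z)-h_{U,B}(z)\big]=\kappa'\,\mathrm P_z(\cR\cap R\ne\emptyset,\text{ the walk fails}).
\end{aligned}
\]
Integrating with respect to $\nu$ and applying \eqref{eq:hit} on both sides, we get
\[
\bbE[\cp(\cC);F]\ge\kappa'\,\mathrm E_z[\cp(\cR);\text{ the walk fails}].
\]
Together with \eqref{eq:russo}, Lemma~\ref{lem:walk} and \eqref{eq:touch}, this proves \eqref{eq:gain}.\medskip

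\noindent{\bf 2nd Step: equality is never reached.} For $0\le s\le s_1:=\log(m_0/m_1)$, put
\[
m_s=m_0\ee^{-s},\qquad g_s=g(m_s),\qquad J=\int_0^{s_1}\sqrt{g_t}\,\dd t,\qquad\sigma_s=J/\sqrt{g_s},
\]
so that $\int_0^{s_1}\dd s/\sigma_s=1$. Define
\[
\kappa(s)=\kappa\exp\Big\{-\frac13-\frac23\int_0^s\frac{\dd t}{\sigma_t}\Big\},\qquad\beta(s)=\frac{2\ee}{\kappa}\int_0^sg_t(1+\sigma_t)\,\dd t.
\]
Then $\kappa(s)$ decreases to $\kappa(s_1)=\kappa/\ee$, and $\beta(s_1)$ is the quantity in \eqref{eq:cost}. It thus suffices to prove $\cD(p^{\beta(s)},\kappa(s),m_s)$ for all $s\le s_1$.

The required inequality is trivial if $z\notin U$ or if $\Pi_{U,B}(z)$ is empty. For each of the finitely many remaining triples $(U,B,z)$, consider the continuously differentiable function
\[
\Phi(s)=\log\theta^{p^{\beta(s)}}_{U,B}(z)-\log\kappa(s)-\log h^{m_s}_{U,B}(z).
\]
By assumption, $\Phi(0)\ge1/3$ for every triple. Suppose that one of these functions vanishes somewhere, and let $s>0$ be the first point at which this happens. Then $\cD(p^{\beta(s)},\kappa(s),m_s)$ holds, and some triple satisfies $\Phi(s)=0$ and $\Phi'(s)\le0$. The first step applies to this triple with $\kappa'=\kappa(s)\ge\kappa/\ee$. The derivative of $\log h^{m_s}_{U,B}(z)$ with respect to $s$ equals $a$. Hence
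\[
\Phi'(s)\ge(1+\sigma_s)\frac{a^2}{2+a}+\frac2{3\sigma_s}-a=\frac2{3\sigma_s}-\frac{2a-\sigma_sa^2}{2+a}\ge\frac2{3\sigma_s}-\frac1{2\sigma_s}>0,
\]
where we used $2a-\sigma_sa^2\le1/\sigma_s$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sprinkle}]
Let $E_\beta$ be the event in the statement. Russo's formula, applied to the sprinkling conditionally on $\omega$, shows that
\[
-\partial_\beta\bbP(E_\beta)=\sum_{e\text{ starting in }U}Q(e)\,\bbP\big(E_\beta,\text{ opening $e$ in $\omega_\beta$ connects $S$ to $B$}\big).
\]
Condition on $\cC_\beta=A$ and on the states, in both $\omega$ and $\omega_\beta$, of the edges that start in $A$. This determines $\cC_0\subseteq A$, hence also whether $E_\beta$ occurs. The edges that start outside $A$ remain independent, and each is open with probability at least $p(e)$. On $E_\beta$, the function $h_{U\setminus A,B}$ vanishes on $A$. The computation leading to \eqref{eq:russo} therefore gives
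\[
-\partial_\beta\bbP(E_\beta)\ge\kappa\,\bbE[\cp(\cC_\beta\cap U);E_\beta]\ge\kappa K\,\bbP(E_\beta),
\]
by monotonicity of the capacity. It remains to integrate in $\beta$.
\end{proof}

\section{Capacity estimates}\label{S5}

\subsection{Green function estimates. Proof of Lemma \ref{lem:green}}\label{S5.1}

\begin{proof}
We prove the two bounds
\begin{equation}\label{eq:hk}
\bar q_j\le(1-\delta)^j+\eta,\qquad\bar q_j\le C(\delta j)^{-1/2}+2/n,\qquad j\ge1.
\end{equation}
They imply the lemma. Indeed, $\bar q_0=1$, and for $m=\delta\mu$ we have
\[
m\sum_{j\ge0}(1-\delta)^j=\mu,\qquad m\sum_{j\ge1}\ee^{-mj}\le1,\qquad m\sum_{j\ge1}\ee^{-mj}(\delta j)^{-1/2}\le\sqrt{\pi\mu},
\]
while $1/n\le\sqrt\mu$ by assumption.

For the first bound, note that by \eqref{eq:sub} a step of $Q_W$ does not increase the largest atom of a measure. In case (OP), all atoms are at most $\eta$ after one step. In the other cases, the chain started at $x$ does not move during $j$ steps with probability at most $(1-\delta)^j$. Given the time of its first move, its new position has law $q(x,\cdot)/q(x)\le\eta$. This proves the first bound, and we turn to the second.\medskip

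\noindent{\bf Cases (CP) and (OP).} We use the Kolmogorov--Rogozin inequality \cite{R61} in the following form. If a finitely supported law on $\mathbb R$ has no atom larger than $1-b$, then its $j$-fold convolution has no atom larger than $C(bj)^{-1/2}$. This extends to $\Z^d$ through an injective additive map from $\Z^d$ to $\mathbb R$. The matrix $Q$ is the restriction of the kernel of a random walk on $\Z^d$, whose steps have no atom larger than $1-\delta$ in case (CP) and $1/2$ in case (OP). The claim follows.\medskip

\noindent{\bf Case (G).} For a finitely supported function $f\geq0$ on $\Gamma$, let $\cE(f)=D^{-1}\sum(f(x)-f(y))^2$, where the sum runs over the edges $\{x,y\}$. We first show that
\begin{equation}\label{eq:nash}
\cE(f)\ge\tfrac1{40}\|f\|_2^6\qquad\text{whenever }\|f\|_1\le1\text{ and }\|f\|_2^2>2/n.
\end{equation}
Let $f$ attain its maximum $f_*$ at $x_0$, so that $\|f\|_2^2\le f_*\le1$. The set $H=\{f\ge f_*/2\}$ satisfies $|H|\le2/f_*<n$, so it is not the whole graph.

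If $|H|\le D/2$, then $x_0$ has at least $D/2$ neighbours outside $H$, and $\cE(f)\ge f_*^2/8$. If $|H|>D/2$, let $x_0,\dots,x_\ell$ be a shortest path from $x_0$ to the complement of $H$. The balls of radius $1$ around the vertices $x_{3i}$ with $0\le3i\le\ell-2$ are disjoint and contained in $H$. There are at least $(\ell-1)/3$ of them, so
\[
\ell\le1+\frac{3|H|}D\le\frac{5|H|}D\le\frac{10}{Df_*}.
\]
The Cauchy--Schwarz inequality along the path gives $\cE(f)\ge f_*^2/(4D\ell)\ge f_*^3/40$. In both situations \eqref{eq:nash} follows.

Now fix $x\in W$. Let $f_j=Q_W^j(x,\cdot)$, extended by $0$ outside $W$, and let $u_j=\|f_j\|_2^2$. The matrix $Q_W$ is symmetric, and its spectrum lies in $[0,1]$ because $\delta q(y)\le1/2$ on $W$. Hence
\[
u_j-u_{j+1}=\langle f_j,(I-Q_W^2)f_j\rangle\ge\langle f_j,(I-Q_W)f_j\rangle=\delta\,\cE(f_j).
\]
As long as $u_j>2/n$, convexity and \eqref{eq:nash} give $u_{j+1}^{-2}-u_j^{-2}\ge2u_j^{-3}(u_j-u_{j+1})\ge\delta/20$. Since $(u_j)$ is non-increasing, $u_j\le\max\{2/n,(20/(\delta j))^{1/2}\}$ for all $j\ge1$ and all $x$. By symmetry and the Cauchy--Schwarz inequality, $\bar q_j\le\max_xu_{\lfloor j/2\rfloor}$. This proves the second bound in \eqref{eq:hk} for $j\ge2$, and it is trivial for $j=1$.
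\end{proof}

\subsection{Lower bounds. Proof of Lemmas \ref{lem:path} and \ref{lem:walk}}\label{S5.2}

\begin{proof}[Proof of Lemma \ref{lem:path}]
Here $Q$ is stochastic and $1\le mT\le2$, so $h\ge\ee^{-4}$ on $U$. The backward walk visits at most one site in each layer. By \eqref{eq:hit}, a full layer of $U$ therefore has capacity at least $\ee^{-4}n$.

In the other case we may assume, by monotonicity, that $A$ consists of exactly one site in each of the first $T$ layers. By \eqref{eq:Gbound}, $\sum_{u\in A}G(u,v)\le g(m)/m$ for every $v\in A$. The energy bound \eqref{eq:energy} then gives
\[
\cp(A)\ge\frac m{2g(m)}\sum_{u\in A}h(u)\ge\frac{\ee^{-4}}{2g(m)}.
\]
Finally, $g(m)\le C/n$ by Lemma~\ref{lem:green} with $\mu=n^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
{\bf 1st Step: the energy.} Let $F$ be the event that the walk fails, and put $\phi=h(1-h)$. By the Markov property,
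\[
\begin{aligned}
I_1&:=\mathrm E_z\Big[\sum_{u\in\cR}h(u);F\Big]=\sum_{u\in U}G(z,u)\phi(u),\\
I_2&:=\mathrm E_z\Big[\sum_{u,v\in\cR}G(u,v)h(v);F\Big]=\sum_{u,v\in U}G(z,u)G(u,v)^2\phi(v).
\end{aligned}
\]
Applying \eqref{eq:energy} to $A=\cR$, and then the Cauchy--Schwarz inequality, we get
\[
I_1^2\le2I_2\,\mathrm E_z[\cp(\cR);F].
\]
Under $\mathrm P_u$, the conditional probability of success given the first $j$ steps is a martingale with values in $[0,1]$. It equals $h(v)$ when the walk is at $v\in U$. Since $t\mapsto t(1-t)$ is concave and non-negative, the sum of $G(u,v)\phi(v)$ over the sites $v\in U$ that lie $j$ layers after $u$ is at most $\phi(u)$. Bounding the other factor $G(u,v)$ by \eqref{eq:Gbound} and summing over $j$, we obtain $I_2\le I_1\,g(m)/m$. Therefore,
\begin{equation}\label{eq:I1}
\mathrm E_z[\cp(\cR);F]\ge\frac{mI_1}{2g(m)}.
\end{equation}

\noindent{\bf 2nd Step: the first moment.} For every $u$, the weights $Q(\gamma)$ of the paths in $\Pi_{U,B}(u)$ sum to at most $1$. Hence $(h^m)^2\le h^{2m}$ by the Cauchy--Schwarz inequality, that is, $\phi\ge h^m-h^{2m}$. Concatenating a path from $z$ to $u$ with a path from $u$ to $B$, we find
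\[
I_1\ge\sum_{u\in U}G(z,u)\big(h^m-h^{2m}\big)(u)=\sum_{\gamma\in\Pi_{U,B}(z)}\ee^{-m|\gamma|}Q(\gamma)\sum_{i=1}^{|\gamma|}\big(1-\ee^{-mi}\big).
\]
The inner sum is at least $\int_0^{|\gamma|}(1-\ee^{-mt})\,\dd t=\psi(m|\gamma|)/m$, where $\psi(t)=t-1+\ee^{-t}$. The weights $\ee^{-m|\gamma|}Q(\gamma)/h(z)$ form a probability measure on $\Pi_{U,B}(z)$, under which $m|\gamma|$ has mean $a$. Since $\psi$ is convex, Jensen's inequality yields
\[
mI_1\ge h(z)\,\psi(a)\ge h(z)\,\frac{a^2}{2+a}.
\]
The last inequality is equivalent to $\ee^{-a}\ge(2-a)/(2+a)$, that is, to $\tanh(a/2)\le a/2$. Inserting this into \eqref{eq:I1} proves the lemma.
\end{proof}

\end{document}
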